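# The Glassey conjecture is true in dimension four and false in every higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Glassey conjecture states that small, smooth, compactly supported data for $\Box u=|u_t|^p$ on $\mathbb R^n$ give global solutions whenever $p>1+2/(n-1)$. Without radial symmetry it has been open for all $n\ge4$. We prove it for $n=4$ and disprove it for every $n\ge5$. For $n=5$ the critical exponent is the golden ratio, rather than the conjectured value $3/2$.

## 1. Results

We consider real solutions of
$$\Box u=u_{tt}-\Delta u=|u_t|^p,\qquad (u,u_t)|_{t=0}=(u_0,u_1)\quad\text{on }\mathbb R^n. \tag{1}$$
In his review of [S], Glassey conjectured that the critical exponent for small data global existence is $p_G(n)=1+2/(n-1)$. The following is known.

- Small data can blow up for $p\le p_G$ (John [J] for $n=3$; Zhou [Z] in general).
- The conjecture holds for $n=2,3$ (Hidano–Tsutaya [HT], Tzvetkov [T]; Sideris [S] for radial data and $n=3$).
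- For $n\ge4$, smooth powers such as $p=2$ are covered by Klainerman's vector field method [Kl].
- For radial data and $p_G<p<n/(n-2)$, small solutions are global (Hidano–Wang–Yokoyama [HWY]).

For the system $\Box u=|v_t|^p$, $\Box v=|u_t|^q$, the sharp existence and scattering theory also assumes radial symmetry [KKS, KK, DLW]. The nonradial problem for $n\ge4$ is recorded as open in [DW].

Put $p_\star=(1+\sqrt5)/2$. Let $\Lambda=(1-\Delta_{S^{n-1}})^{1/2}$ and $\|f\|_{\mathcal H}^2=\|f\|_{H^\sigma}^2+\|\Lambda^\sigma f\|_{L^2}^2$.

**Theorem 1.** *Let $n=4$ and $p>5/3$, or $n=5$ and $p>p_\star$. There are $\sigma>2$ and $\epsilon_0>0$ such that, if $\||D|u_0\|_{\mathcal H}+\|u_1\|_{\mathcal H}\le\epsilon_0$, then (1) has a global solution for which $(|D|u,u_t)$ is continuous and bounded in $\mathcal H$. It scatters in $\mathcal H$, and it is the unique finite-energy solution with $u_t\in L^{p-1}_{\rm loc}L^\infty$.*

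A *past set* is a relatively open subset of $\{t\ge0\}$ that contains the backward light cone of each of its points. A *global weak solution* is a distributional solution on $\{t>0\}$ with $u_t\in L^p_{\rm loc}$.

**Theorem 2.** *Let $n\ge5$ and $p_G(n)<p<p_\star$. There is a sequence of data, supported in the unit ball and tending to $0$ in $C^\infty$, each with the following property. Problem (1) has a $C^1$ solution on a past set $\Omega$, and this solution has no extension to a global weak solution.*

By the energy inequality on cones, any finite-energy solution with $u_t\in L^{p-1}_{\rm loc}L^\infty_{\rm loc}$ agrees with the $C^1$ solution on $\Omega$. So no such solution is global. The same holds in any class of solutions with local weak–strong uniqueness.

Since $p_G(4)=5/3$, and $p_G(n)\le 3/2<p_\star$ for $n\ge5$, **the conjecture holds exactly for $n\le4$, and the critical exponent for $n=5$ is $p_\star$.**

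We do not treat $p=p_\star$, and for $n\ge6$ we do not determine all exponents with global existence. The data in Theorem 2 are $\epsilon$ times a bounded family in $C_c^\infty$; the profile depends on $\epsilon$.

**The mechanism.** Suppose $u_t$ vanishes simply on a piece of the null plane $s=x_1-t=0$. Then the nonlinearity emits a singularity $|s|^p$. A flat singular front decays like $t^{-p}$ rather than $t^{-(n-1)/2}$, as in Wu's "electromagnetic missiles" [W]. The potential $|u_t|^{p-1}$ is then not integrable in time if $p(p-1)<1$, that is, if $p<p_\star$. To obtain actual blow-up, we stack weak beams of many widths along one null ray, in the spirit of Lindblad's examples [L].

Throughout, $\alpha=p-1$, $m=(n-1)/2$ and $F(w)=|w|^p$.

## 2. Proof of Theorem 1

We use Kateb's theorem [Ka]: for $p>1$, $0<\sigma<p+\frac12$ and real $f$ on $\mathbb R^d$,
$$\||f|^p\|_{H^\sigma}\lesssim\|f\|_\infty^{p-1}\|f\|_{H^\sigma}.$$
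Pineau and Taylor [PT] exploited this extra half derivative for other equations. Applying the estimate on $\mathbb R^n$, and in charts on each sphere, gives
$$\|F(f)\|_{\mathcal H}\lesssim\|f\|_\infty^\alpha\|f\|_{\mathcal H}. \tag{2}$$

Choose $\sigma<p+\frac12$ and $\gamma>1/\alpha$ as follows.

- (a) If $n=4$, or if $n=5$ and $p>2$, take $\sigma>n/2$ and $\gamma=m$.
- (b) If $n=5$ and $p_\star<p\le2$, take $\sigma>2$ and $\gamma<\sigma-\frac12$. This is possible because $1/\alpha<p$.

Let $\tilde q=\max(2,2\alpha)$ and define $q>2$ by $2/q+\alpha/\tilde q=1$. Let $\chi_R$, $R=1,2,4,\dots$, be a radial dyadic partition of unity, and let $U(t)=e^{\pm it|D|}$.

The classical local energy estimate (see [KSS]) is $\|\chi_RU(t)f\|_{L^2L^2}\lesssim R^{1/2}\|f\|_2$. Commuting derivatives in it and in its dual, and interpolating, gives for $2\le a\le\infty$
$$\|\chi_RUf\|_{L^a\mathcal H}\lesssim R^{1/a}\|f\|_{\mathcal H},\qquad
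\Big\|\int U(-t)\chi_RG\,dt\Big\|_{\mathcal H}\lesssim R^{1/a}\|G\|_{L^{a'}\mathcal H}. \tag{3}$$
We claim that
$$\|\chi_RUf\|_{L^{\tilde q}L^\infty}\lesssim R^{1/\tilde q-\gamma}\|f\|_{\mathcal H}. \tag{4}$$

For $R\ge2$, $a>\frac12$ and $b>m$, Sobolev embedding in the radial and angular variables gives
$$\|\chi_Rg\|_\infty\lesssim R^{-m}\|\Lambda^b\chi_Rg\|_{H^a}.$$
For $R=1$ we use the ordinary embedding instead. In case (a), take $a+b=\sigma$; then (4) follows from (3).

In case (b), $\tilde q=2$. The same argument bounds the contribution of frequencies $|\xi|\le R$ by $R^{-3/2+a+b-\sigma}\|f\|_{\mathcal H}$. This suffices when $a+b$ is close to $5/2$.

Now let $w=Uf_\lambda$, where $f_\lambda$ has frequency $|\xi|\approx\lambda\ge R$. Let $P_\Sigma$ be the Fourier restriction to a sector $\Sigma$ of aperture $\approx\theta$. The associated $TT^*$ kernel is $O(\lambda^5\theta^4(1+\lambda\theta^2|t|)^{-2})$, so
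$$\|P_\Sigma w\|_{L^2L^\infty}\lesssim\lambda^2\theta\|P_\Sigma f_\lambda\|_2 .$$
For each dyadic $\theta\in[1/R,1]$, fix a boundedly overlapping cover by such sectors.

Given $X$ with $|X|\approx R$, decompose $\int e^{iX\cdot\xi}\hat w\,d\xi$ according to the angle $\theta$ between $\xi$ and $\pm X$, with $O(1)$ pieces for each $\theta$. On each piece except the innermost ones, some $|X_i\xi_j-X_j\xi_i|$ is $\gtrsim R\lambda\theta$. Integrate by parts there once with the rotation field $\Omega_{ij}$. The resulting symbols are adapted to $\lambda\times(\lambda\theta)^4$ boxes, and $\lambda\theta\ge1$. Hence
$$|w(t,X)|\lesssim\sum_\theta (R\theta)^{-1}\max_{\Sigma,i,j}\big(\|P_\Sigma w(t)\|_\infty+\lambda^{-1}\|P_\Sigma\Omega_{ij}w(t)\|_\infty\big).$$
Bounding the maximum by an $\ell^2$ sum, we get
$$\|\chi_Rw\|_{L^2L^\infty}\lesssim \frac{\log 2R}{R}\big(\lambda^2\|f_\lambda\|_2+\lambda\|\Lambda f_\lambda\|_2\big)\lesssim\frac{\log 2R}{R}\,\lambda^{2-\sigma}\|f\|_{\mathcal H}.$$
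Summing over $\lambda\ge R$ proves (4).

We solve for $w=u_t$ in
$$w=w_{\rm free}+\int_0^t\cos((t-t')|D|)F(w)\,dt',$$
using the norm
$$\|w\|=\sup_R\big(R^{-1/q}\|\chi_Rw\|_{L^q\mathcal H}+R^{\gamma-1/\tilde q}\|\chi_Rw\|_{L^{\tilde q}L^\infty}\big).$$
By (2) and Hölder's inequality,
$$\sum_RR^{1/q}\|\chi_RF(w)\|_{L^{q'}\mathcal H}\lesssim\sum_RR^{1-\gamma\alpha}\|w\|^p\lesssim\|w\|^p .$$
Since $q'<2$, estimates (3), (4) and the Christ–Kiselev lemma [CK] show that the iteration preserves a small ball.

The same computation with $L^2$ in place of $\mathcal H$ shows that the iteration contracts the metric $\sup_RR^{-1/q}\|\chi_R(w-w')\|_{L^qL^2}$, in which the ball is complete. This gives a solution with $u_t\in L^{\tilde q}L^\infty$. Continuity and scattering follow from the second estimate in (3). Uniqueness follows from the energy inequality and Gronwall's lemma. ∎

## 3. Estimates ahead of a null plane

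From now on $n\ge5$ and $p_G<p<p_\star$. Thus
$$m\alpha>1,\qquad \nu:=1-p\alpha\in(0,1),\qquad p<1.62<m.$$

Write $X=(x_1,x)$ and $s=x_1-t$, and use coordinates $(t,s,x)$. With $L=\partial_t+\partial_{x_1}$, the time derivative at fixed $s$,
$$\partial_t=L-\partial_s,\qquad \Box=L^2-2L\partial_s-\Delta_x .$$
In these coordinates $\mathcal C(t)=\cos(t|D|)$ has multiplier $e^{it\xi_1}\cos t|\xi|$. A point $(t',s',x')$ can influence $(t,s,x)$ only if
$$s'\ge s,\qquad |x-x'|^2\le2(t-t')(s'-s). \tag{5}$$

Measure $(t,s,x)$ in units $(\ell,h,\sqrt{\ell h})$ and let $h/\ell\to0$. One half of the cosine oscillates away, and the multiplier converges weak-$*$ in $L^\infty$:
$$\mathcal C(t)\rightharpoonup\tfrac12S(t),\qquad S(t)=e^{-it|\xi'|^2/2\xi_1}. \tag{6}$$
In particular, $S$ also obeys (5).

### Local norms

Let $P^k$ have norm $\sum_{|a|\le k}\sup|\widehat{\partial^af}|$, where $k\ge10n$. A *box* at time $t$ is
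$$Q(t,h,y)=\{h<s<4h,\ |x-y|^2<th\}.$$
Let $\|f\|_Q$ be the infimum of the $P^k$ norms of the extensions of $f(hs,y+\sqrt{th}\,x)$ from $Q(1,1,0)$. We need three local properties.

**(N1)** $C^k\subset P^k\subset C^{k-n-1}$. Thus a norm bound and pointwise smallness imply norm smallness, after lowering $k$ by $n+2$. We do this only finitely often, starting from a large $k$.

**(N2)** $P^k$ is an algebra on which smooth functions act boundedly. Indeed, in each term of the Leibniz or chain rule, all factors but one lie in $C^{n+1}$. After localization, their Fourier transforms are integrable.

**(N3)** For $0<\theta\le1$, the zoom $f\mapsto f(\theta s,y+\sqrt\theta x)$ is uniformly bounded. Derivatives of order $i\le k-n-1$ are bounded functions. For larger $i$, the Fourier transform gains a factor $\theta^{i/2-1-m}\le1$.

### Weights

For a bounded, compactly supported, nonzero $M\ge0$ on $\mathbb R^{n-1}$, put
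$$W_j[M]=t^{-m}\int M(x')\Big(s+\frac{|x-x'|^2}{2t}\Big)^{p-m-j}dx',\qquad W=W_0,$$
$$\Phi[M]=s^{p-2}K_{ts}*M,\qquad K_h(x)=h^{1/4}(h+|x|^2)^{-m-1/4}.$$
Each of these functions varies by at most a constant factor on a box. Direct integration and Cauchy–Schwarz give
$$\int_s^\infty\Phi\,ds'\approx W_1,\qquad \int_s^\infty s'\Phi\,ds'\approx W,\qquad W_1^2\le WW_2\lesssim W\Phi. \tag{7}$$
All constants in this section are independent of $M$.

**Lemma 3.** *Let $0<t'\le t$, and let $E$ be $S(t-t')$ or $\mathcal C(t-t')$. In the second case assume that $t'\ge1$ and that $f$ is supported in $s\le B$, with $B$ fixed. Suppose $\|f\|_Q\le\Phi(t')$ on all boxes at time $t'$ in $\{s>s_0\}$. Then $\|Ef\|_Q\lesssim\Phi(t)$ on all boxes at time $t$ in $\{s>s_0\}$. The same holds with weight $s^{1/10}\Phi$.*

*Proof.* First let $E=\mathcal C(t-t')$, and let $f$ be supported in a fixed dilate of $Q(t',h',0)$, with rescaled $P^k$ norm $1$. The fields
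$$h'\partial_s,\qquad \sqrt{h'/t}\,(x_1\partial_j-x_j\partial_1)$$
commute with $\cos((t-t')|D|)$. Applying at most $k$ of them to $f$ gives functions with Fourier transform $O(h'(t'h')^m)$. The multiplier of $E$ is bounded, so the same holds for $Ef$.

Now rescale $(s,x)$ by $(h',\sqrt{th'})$. The bound becomes $(t'/t)^m$, and the fields become $\partial_s$ and $(1+h's/t)\partial_j-x_j\partial_s$. These span all derivatives near any bounded subset of $\{s\ge0\}$. By (N3),
$$\|Ef\|_{Q(t,h,y)}\lesssim(t'/t)^m\qquad(h\le h').$$
By (5), the left side vanishes unless $|y|^2\lesssim th'$. By (6), both statements also hold for $S$.

For general $f$, cover $\{s>h\}$ by boxes $Q(t',2^jh,y')$, $j\ge0$, and use a partition of unity. The sum over boxes also defines $S(t-t')f$. We obtain
$$\|Ef\|_{Q(t,h,y)}\lesssim\sum_{j\ge0}\big(K_{2^jth}*\Phi(t',2^jh)\big)(y)\lesssim\sum_{j\ge0}2^{j(p-7/4)}\,\Phi(t,h,y).$$
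Here we used $K_a*K_b\lesssim K_a$ for $b\le a$, and $K_{2^ja}\le2^{j/4}K_a$. The series converges even with an extra factor $2^{j/10}$. ∎

### Stability

We work on domains $\{s>s_0,\ t_0<t<\mathcal T(s)\}$ with $\mathcal T$ nondecreasing. For $z$ with $z,z_s\to0$ as $s\to\infty$, put
$$\|z\|_t=\sup_Q\|z_{ss}\|_Q/\Phi,$$
where $Q$ ranges over boxes in the time-$t$ slice. We let $E$ act on $z$ by acting on $z_{ss}$ and integrating twice from $s=\infty$. Lemma 3 then reads $\|Ez\|_t\lesssim\|z\|_{t'}$.

Define the algebra norm
$$[z]_Q=\sum_{j\le2}(W/\Phi)^{j/2}\|\partial_s^jz\|_Q .$$
Split $z_{ss}$ dyadically in $s$, integrate each piece at its own scale, and apply (N3) and (7). This gives $[z]_Q\lesssim W\|z\|_t$. With (N2), we conclude:

**(Lip)** If $w\gtrsim\varpi\gtrsim W$ and $[w]_Q\lesssim\varpi$ on each box, then $z\mapsto F(w+z)-F(w)$ is $C\sup\varpi^\alpha$-Lipschitz on a small ball of $\|\cdot\|_t$.

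Picard iteration and Lemma 3 give the following.

**Lemma 4.** *Consider the equation $z=z^0+\int_{t_0}^tE(t-t')N(t',z)\,dt'$. Suppose that $z_a$ satisfies it up to a defect of norm at most $d$. Suppose that $N(t,\cdot)$ is $a(t)$-Lipschitz on the ball of radius $c$ about $z_a(t)$, where $\int a\le K$. If $de^{CK}\le c$, there is a solution with $\|z-z_a\|_t\le de^{CK}$.*

## 4. The paraxial equation

Under the limit (6), the equation for $w=u_t$ becomes
$$\mathcal Pw:=2Lw-\int_s^\infty\Delta_xw\,ds'=F(w). \tag{8}$$
Differentiation shows that $\mathcal PW[M]=0$.

For functions bounded in our norms, $\mathcal Pz=f$ is equivalent to Duhamel's formula with source term $\frac12\int S(t-t')f\,dt'$. To see this, cut $z_s$ off at large $s$; the error contributes only to the tail of the series in Lemma 3.

We say that $w$ has *data* $M$ if $\|w-W[M]\|_t\to0$ as $t\to0$. Note that $\partial_s^2W[M]\to c\,s^{p-2}M$ as $t\to0$, with $c>0$.

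Fix a radially nonincreasing $M_1\in C_c^\infty(\{|x|<1\})$, normalized so that $W[M_1](t,0,0)=t^{-p}$. Put $M_\lambda=\lambda^{2p}M_1(\lambda\,\cdot)$ and $\varrho=ts+|x|^2$. Then
$$W[M_\lambda]=W[M_1](t,\lambda^2s,\lambda x)\approx t^{-p}(1+\lambda^2\varrho)^{p-m}.$$
The function $\omega(s)=W[M_1](1,s,0)$ decreases strictly from $1$ to $0$, and $W[M_1]\le t^{-p}\omega(ts)$.

**Proposition 5.** *For each small $\delta>0$ there are $\eta,\lambda,\mu_0>0$ and $0\le M\in C_c^\infty(\{|x|<1\})$ with the following property. If $|M'-M|\le\mu_0M$, then (8) has a solution $w_*$ with data $M'$ on*
$$\Omega_\lambda=\{\lambda^2s>1,\ 0<t<1-\eta(\omega(\lambda^2s)+\delta)\}.$$
*It satisfies $\sup_t\|w_*\|_t<\infty$ and $w_*\gtrsim W[M]$. Moreover,*
$$\tfrac12\le\big[\tfrac\alpha2\eta(\vartheta-\omega(s))\big]^{1/\alpha}\,w_*\big(1-\eta\vartheta,\lambda^{-2}s,\lambda^{-1}\sqrt\eta\,x\big)\le2 \tag{9}$$
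*for $1<s<5$, $|x|<1$ and $\omega(s)+\delta<\vartheta<1$.*

*Proof.* Let $\ell_*=(2\nu/\alpha)^{1/\alpha}$. For $0\le\ell\le\ell_*$, the functions
$$b_\ell(t)=\ell t^{-p}\big(1-(\ell/\ell_*)^\alpha t^\nu\big)^{-1/\alpha}$$
satisfy $2(t^pb_\ell)'=t^pb_\ell^p$. Put $b=b_{\ell_*}$ and $G=(1-t^\nu)^{-p/\alpha}$, so that $2G'=F'(b)G$.

**Step 1: a weak beam on the background $b$.** Put $\eta_1=\eta\ell_*\nu/\alpha$. On $\Omega_1$ we solve
$$\mathcal Pz=F(b+z)-F(b)\quad\text{with data }\eta_1M_1.$$
In this step $W=W[M_1]$, and constants may depend on $\delta$ but not on $\eta$.

Write $z=\eta_1GZ$ and
$$e=\frac{\eta_1G}{b}=\frac{\eta\nu t^p}{\alpha(1-t^\nu)},\qquad \mathcal N(y)=(1+y)^p-1-py.$$
The equation becomes $\mathcal PZ=b^\alpha e^{-1}\mathcal N(eZ)$, with data $M_1$. For small $\eta$, on $\Omega_1$ we have
$$\alpha eW\le\frac{\eta\,\omega(ts)}{1-t}\le1-\frac\delta3 .$$

Let $H(y)=(1-\alpha y)^{-1/\alpha}-1$. Take $Z_a=W$ for $t\le\frac12$ and $Z_a=e^{-1}H(eW)$ for $t>\frac12$. We have the identities
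$$\alpha(yH'-H)=\mathcal N(H),\qquad e'/e=p/t+\tfrac\alpha2b^\alpha .$$
They show that for $t>\frac12$ the residual $\mathcal PZ_a-b^\alpha e^{-1}\mathcal N(eZ_a)$ equals
$$\frac{2p}{\alpha te}\mathcal N(H)+2(H'-1)LW-\int_s^\infty\Delta_x(Z_a-W)\,ds'.$$
For $t>\frac12$ and $s>1$, we have $|L^i\partial_s^j\partial_x^aW|\lesssim\varrho^{p-m-j-|a|/2}$. So this residual has norm $O(\eta/(1-t))$.

For $t\le\frac12$ the residual has norm $O(\eta t^{-p\alpha})$, and the jump at $t=\frac12$ is $O(\eta)$. The total defect is therefore $O(\eta\log(1/\eta))$.

By (N2), the Lipschitz constant near $Z_a$ is $O(\eta t^{-p\alpha}(1-t)^{-2})$. Its integral over $t<1-\eta\delta$ is $O(1)$. Lemma 4 gives a solution $Z=Z_a+o(1)$ as $\eta\to0$.

In particular $z\gtrsim\eta W$, and for $t>\frac12$,
$$b+z=(1+o(1))\,b\,(1-\alpha eW)^{-1/\alpha}.$$
Hence for $b+z$ and $\lambda=1$, the middle expression in (9) tends uniformly to $1$. Fix a small $\eta$. From now on constants may depend on it.

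**Step 2: building $b$ out of many weak beams.** Let $\kappa=\ell_*/N$, $W^j=W[M_{2^j}]$ and $\Phi^j=\Phi[M_{2^j}]$. Put
$$A=\sum_{j=1}^Ng_j(t)W^j,\qquad g_j=t^p(b_{j\kappa}-b_{(j-1)\kappa}),\qquad \Phi_A=\kappa\sum_j\Phi^j.$$
Then $g_j(0)=\kappa$, $g_j\approx\kappa$ and $A\le A(t,0,0)=b$. Also $2g_j'=F'(\tilde b_j)g_j$ for some $\tilde b_j\in[b_{(j-1)\kappa},b_{j\kappa}]$. Therefore
$$\partial_s^2(F(A)-\mathcal PA)=\sum_j\big(F'(A)-F'(\tilde b_j)\big)g_jW^j_{ss}+F''(A)A_s^2. \tag{10}$$

At a given point, let $j_0\in\{1,\dots,N\}$ be the index nearest to $\log_4(1/\varrho)$. We use two facts.

First, $|t^pW^j-1|\lesssim2^j\sqrt\varrho$ and $t^pW^j\lesssim(4^j\varrho)^{p-m}$. Summing these bounds gives
$$|A-\tilde b_j|\lesssim\kappa t^{-p}(1+|j-j_0|).$$

Second, $s^{2-p}\Phi^j\approx4^{pj}$ when $4^j\varrho\ll1$, and $s^{2-p}\Phi^j\approx4^{(p-m)j}K_{ts}(x)$ when $4^j\varrho\gg1$. Hence
$$\kappa\Phi^j\lesssim2^{-c|j-j_0|}\Phi_A.$$

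Since $F'$ is $\alpha$-Hölder, the sum in (10) is $O(\kappa^\alpha t^{-p\alpha}\Phi_A)$.

Next, $W_1[M_{2^j}]\approx t^{1-p}4^j(1+4^j\varrho)^{p-m-1}$, so $|A_s|\lesssim\kappa W_1[M_{2^{j_0}}]$. Together with $A\gtrsim\kappa W^{j_0}$ and (7), this gives the same bound for the last term in (10). Thus
$$|\partial_s^2(F(A)-\mathcal PA)|\lesssim\kappa^\alpha t^{-p\alpha}\Phi_A. \tag{11}$$

**Step 3: superposition.** Put
$$z_\lambda=z(t,\lambda^2s,\lambda x),\qquad w_a=A+z_\lambda,\qquad M=\kappa\sum_jM_{2^j}+\eta_1M_\lambda,$$
and let $\Phi_z=\Phi[\eta_1M_\lambda]$. Use the norm defined by $M$. Uniformly in $N$ and $\lambda$,
$$w_a\approx W[M]\lesssim t^{-p},\qquad \|w_a\|_t\lesssim1.$$
Since $t^{-p\alpha}$ is integrable, (Lip) and Lemma 4 apply with constants independent of $N$ and $\lambda$.

Besides (11), the residual contains $\partial_s^2[F(A+z_\lambda)-F(A)-F(b+z_\lambda)]$. Put $\beta=\min(1,z_\lambda/A)$. By the chain rule and (7), this term is bounded by
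$$Ct^{-p\alpha}\Big(\beta\Phi_A+(1-A/b)\Phi_z+\sqrt{\beta\Phi_A\Phi_z}\Big).$$

Fix $N$ and $t$, and let $\lambda\to\infty$ along any sequence of points of $\Omega_\lambda$. After passing to a subsequence:

- either $\lambda^2\varrho\to\infty$, and then $\beta\to0$; or $\lambda^2\varrho$ is bounded, and then $\Phi_A/\Phi_z\to0$ because $\lambda^2s>1$;
- either $\varrho\to0$, and then $A/b\to1$; or $\varrho$ is bounded below, and then $\Phi_z/\Phi_A\to0$.

So the bracket is $o(\Phi_A+\Phi_z)$, uniformly in $(s,x)$.

The full residual has norm $O(t^{-p\alpha})$. By (N1) and dominated convergence in $t$, the defect is arbitrarily small if we take first $N$ and then $\lambda$ large. Replacing $M$ by $M'$ adds $O(\mu_0)$ to the defect.

Lemma 4 now gives $w_*$. On the set in (9) we have $A\to b$ as $\lambda\to\infty$, so (9) follows from Step 1. ∎

## 5. Smooth data that emit the singularity

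From here on we prescribe data at $t=1$. Fix $M$ and $\mu_0$ from Proposition 5, and put $s_\epsilon=\epsilon^{4p\alpha/\nu}$.

**Proposition 6.** *There are $B>0$ and, for a sequence $\epsilon\to0$, data equal to $\epsilon$ times a bounded family in $C_c^\infty$, with the following properties. Let $\mathcal K=\{|X|\le t+B\}$.*

*(a) The data are those of $u^b+v$, where $u^b$ solves the equation in (1) on $\{t\ge1,\ s>0\}$ and $v$ is a free wave supported in $\mathcal K$. Put $w^b=u^b_t$ and $\bar w=w^b+v_t$. On boxes meeting $\mathcal K$ with $t\ge5$, both $w^b$ and $\bar w$ are $\approx\epsilon t^{-m}$, and they and their first two $s$-derivatives have box norm $O(\epsilon t^{-m})$.*

*(b) The solution $u$ exists for $1\le t\le5$, $s>s_\epsilon$. The function $g=\partial_s^2[F(u_t)-F(w^b)]$ satisfies $\|g\|_Q\lesssim\epsilon^ps^{p-2}$. As $\epsilon,s\to0$, we have $\epsilon^{-p}s^{2-p}g\to\Gamma(t,x)$ pointwise. Here $\int\Gamma\,dt=cM'$, with $c>0$ and $|M'-M|\le\mu_0M$.*

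*Proof.* Divide $u$ by $\epsilon$, so that $\Box u=\varsigma F(u_t)$ with $\varsigma=\epsilon^\alpha$. On the plane $s=0$, let
$$\mathcal Z=\{2\le t\le2+M(x)/\max M,\ |x|\le1\},\qquad \Pi=\{1\le t\le5,\ |x|\le2\}.$$
Choose a smooth $\psi$ with values in $[0,1]$ and zero set $\mathcal Z$, equal to $1$ outside a small neighbourhood of $\mathcal Z$. Put $\theta=e^{1-1/\psi}$. Then $|\partial^a\theta|\lesssim\theta^{1-\iota}$ for every $a$ and every $\iota>0$.

**Step 1: prescribing traces.** Let $\phi$ be smooth on the plane and supported in $\Pi$, and let $B$ be large. We construct a free wave $\mathcal E\phi$, with smooth data in $|X|\le B$, such that
$$(\mathcal E\phi)_t=\phi\ \text{ on }\Pi,\qquad |(\mathcal E\phi)_t-\phi|\le C_\phi B^{1-n}\ \text{ on }\{s=0,\ t\ge1\}.$$

With $\tau=(t+x_1)/2$, we have $\Box=-2\partial_\tau\partial_s-\Delta_x$. Put $\phi_0=\phi$ and $\phi_{j+1}=\frac12\int_\tau^\infty\Delta_x\phi_j$. Let $y_0$ be a Borel sum of $\sum\phi_js^j/j!$, supported in $s\le1$, $\tau\le5$, $|x|\le2$.

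Then $\Box y_0$ vanishes to infinite order on $s=0$. Extend it by zero to $s<0$, and solve $\Box y_1=-\Box y_0$ backward from $t=\infty$. The smooth function $y_1$ vanishes for $s\le0$. So $y=y_0+y_1$ is a free wave on $\{s\ge0,\ t\ge1\}$, with bounded support and trace $\phi$.

Extend the Cauchy data of $y$ to $C_c^\infty$. Give $\mathcal E\phi$ the data
$$\big(\chi_B\Delta^{-1}y_t(1),\ y(1)\big),$$
where $\chi_B$ is a cutoff to $|X|\le B$, equal to $1$ for $|X|\le B/2$. Then $(\mathcal E\phi)_t-y$ is a free wave with data $(0,h_B)$. Here $h_B$ is supported in $B/2\le|X|\le B$, and $\partial^ah_B=O(B^{-n-|a|})$. Both claims follow.

The construction can be made uniformly for bounded families of $\phi$, and respects multiplication of such families by scalars. Fix $B$ so that the error is at most $\frac12$ for $\phi=\theta-1$.

**Step 2: a positive radial background.** We choose $\mu$ small, then $R$ large, then $\varsigma\le R^{-2}$ small. Put
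$$C_0=100B,\qquad r=|X+Re_1|,\qquad \rho=r-R-t\ge s.$$
All boxes meeting $\mathcal K$ lie in $\rho\le12B$.

Let $f$ be smooth, equal to $1+\rho$ on $[0,2C_0]$, positive on $[0,3C_0)$, equal to $e^{-1/(3C_0-\rho)}$ just below $3C_0$, and zero beyond. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$U_0=\int_\rho^\infty f+(1-\mu)\int_{\rho+2t}^\infty\chi(\cdot/C_0).$$
This is a one-dimensional wave in $(t,r)$, with
$$V:=(U_0)_t=f(\rho)-(1-\mu)\chi\big((\rho+2t)/C_0\big)\ge\mu f .$$

We seek $u^b=(R/r)^mU$ on $\rho\ge0$, where $U$ has the data of $U_0$. (Extend these data smoothly and radially to $\rho<0$.) The equation is
$$U_{tt}-U_{rr}=J:=-m(m-1)r^{-2}U+\varsigma(R/r)^{m\alpha}F(U_t).$$
By d'Alembert's formula, the $t$ and $r$ derivatives of $U-U_0$ are
$$\tfrac12\int_1^t\big[J(t',\rho+2t-2t')\pm J(t',\rho)\big]\,dt'.$$

Measure $\partial_\rho^j(U_t,U_r)$, $j\le k+2$, in the sup norm relative to $f_j=f\,(3C_0-\rho)^{-2j}$. We have $f_j(\rho')\lesssim f_j(\rho)$ for $\rho'\ge\rho$, and $F$ is Lipschitz near $V$ in this norm. Since $m\alpha>1$, the coefficients in $J$ have time integrals $O(R^{-1}+\varsigma R)$. A contraction therefore gives a global solution with $U_t=V+O(1/R)$.

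The past of $\{t\le5,\ 0\le\rho\le12B\}$ lies where $U_t\ge\mu/2$, so the nonlinearity is smooth there. By persistence of regularity, $w^b=\mu+s+O(1/R)$ in $C^\infty$ on $\mathcal K\cap\{t\le5,\ s\ge0\}$.

Let $\chi_{\mathcal Z}$ be a cutoff supported in $\Pi$ and equal to $1$ near $\mathcal Z$. Put
$$v^0=\mu\,\mathcal E(\theta-1)+\mathcal E\big(\chi_{\mathcal Z}(\mu-w^b|_{s=0})\big),\qquad w^0=w^b+v^0_t.$$
For $t\le5$, the trace of $w^0$ is $\mu\theta$ near $\mathcal Z$ and is positive elsewhere in $\mathcal K$. Also $w^0_s=1+O(\mu)$. Hence $w^0\gtrsim\theta+s$ on $\mathcal K$ for $t\le5$.

For later times, consider the region $s\ge0$, $\rho\le12B$.

- For $5\le t\le C_0$, we have $w^0\ge\mu+s-\mu(\frac12+Cs)-O(1/R)>0$.
- For $t\ge C_0$, we have $w^b\ge\frac12(R/r)^m$ and $|v^0_t|\lesssim\mu t^{-m}$.

Thus $w^0\approx t^{-m}$ for $t\ge5$.

The derivatives $\partial_s^j(\sqrt t\,\partial_x)^a$ of $w^b$, and of free waves with $C_c^\infty$ data, are $O(t^{-m})$ on these boxes. For free waves, write $x_1\partial_j=\Omega_{1j}+x_j\partial_1$ and use $|x|\lesssim\sqrt t$. So (a) holds for any $v=v^0+O(\varsigma)$.

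**Step 3: keeping the zero set.** Fix $\gamma\in(1,p)$ so close to $p$ that $\varsigma s_\epsilon^{\gamma-p}\to0$. Let $\mathcal A$ be the space of smooth functions on $\{1\le t\le5,\ s>0\}$, supported in $\mathcal K$, such that
$$|L^i\partial_x^a\partial_s^jy|\le C_{iaj}(1+s^{\gamma-j}),$$
and such that all derivatives are bounded for $t\le\frac32$. These functions have smooth traces on $s=0$.

*The operator $\mathcal Dy=\int_1^t\mathcal C(t-t')y\,dt'$ is continuous on $\mathcal A$.* Split off the smooth part of $y$ near $t=1$. On the remainder, $\mathcal D$ commutes with all derivatives. By (5), $\mathcal C$ is a contraction on $L^2(s>h)$. For $j\ge3$, the derivatives above have $L^2(s>h)$ norm $O(h^{\gamma-j+1/2})$. Sobolev embedding gives the required bounds for $j\ge3$, and integration in $s$ gives the rest.

*The nonlinearity is controlled in $\mathcal A$.* Suppose that $w-w^b$ is bounded in $\mathcal A$, that $w\gtrsim\theta+s$, and that $w$ has trace $\mu\theta$ near $\mathcal Z$. A derivative of $F(w)$ containing $\partial_s^j$ is a sum of terms $w^{p-l}\prod_{i=1}^l\partial^{a_i}w$. Factors without $\partial_s$ are $O(w^{1-\iota})$. Let $l'$ be the number of other factors.

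- If $l'\le1$, the term is $O(1+s^{\gamma-j})$.
- If $l'\ge2$, it is $O(w^{p-l'-l\iota}s^{l'-j})=O(s^{\gamma-j})$ for small $\iota$.

So $F(w)-F(w^b)$ is bounded in $\mathcal A$. The difference of two such functions $w,w'$ has zero trace near $\mathcal Z$. The same count, applied to the mean value formula, shows that $w-w'=O(\varsigma^j)$ in $\mathcal A$ implies $F(w)-F(w')=O(\varsigma^j)$ in $\mathcal A$.

Now iterate, with $w^{-1}=w^b$:
$$v^{j+1}=v^j-\varsigma\,\mathcal E\big(\chi_{\mathcal Z}\,\mathcal D[F(w^j)-F(w^{j-1})]|_{s=0}\big),$$
$$w^{j+1}=w^b+v^{j+1}_t+\varsigma\,\mathcal D[F(w^j)-F(w^b)].$$
By induction, for each fixed $j$ and small $\varsigma$, the trace of $w^j$ is $\mu\theta$ near $\mathcal Z$, $w^j\gtrsim\theta+s$, and $w^{j+1}-w^j=O(\varsigma^{j+1})$ in $\mathcal A$.

**Step 4: the exact solution.** Take $v=v^j$ for a large fixed $j$. Then $u_t=w^j+y$, where
$$y=\varsigma\,\mathcal D[F(w^j+y)-F(w^j)]+O(\varsigma^{j+1}).$$
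On $s>s_\epsilon$ we have $w^j\gtrsim s_\epsilon$ and $|(s_\epsilon\nabla)^aw^j|\lesssim w^j$. Use a fixed high Sobolev norm on $\{s>s_\epsilon\}$, formed with the derivatives $s_\epsilon\nabla$.

Since $s_\epsilon$ is a fixed power of $\varsigma$, for large $j$ the right side is a contraction on the ball of radius $\varsigma^j$. Its fixed point is supported in $\mathcal K$ and is $O(\varsigma s_\epsilon^2)$ in $C^{k+2}$.

Put $w=u_t$. Since $|\nabla\theta|\lesssim\sqrt\theta$, the derivatives $(s\partial_s)^i(\sqrt s\,\partial_x)^aw$ are $O(w)$. Therefore
$$\|F''(w)w_s^2\|_Q\lesssim s^{p-2},\qquad \|F'(w)w_{ss}\|_Q\lesssim1+\varsigma s^{\gamma-2}.$$
This proves the bound on $g$.

Along a sequence $\epsilon\to0$, the function $w^0_s|_{s=0}$ converges to some $a_*=1+O(\mu)$. On $\mathcal Z$ we have $w=s(a_*+o(1))$. Off $\mathcal Z$, $w$ stays bounded below as $s\to0$. Hence
$$\Gamma=p\alpha\,a_*^p\,1_{\mathcal Z}.$$
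Its time integral is $c(1+O(\mu))M$. This proves (b). ∎

## 6. Proof of Theorem 2

Take the data of Proposition 6. In this section the weights $W^+,\Phi^+$ and the norms are those of $1_{\{|x|\le3B\}}$. With $\zeta=s+(1+|x|^2)/t$,
$$W^+\approx W[M']\approx t^{-m}\zeta^{p-m},\qquad \Phi^+\lesssim t^{-m}s^{p-2}\zeta^{-m}.$$

For $t\ge5$ we seek $u_t=\bar w+z$, with $z$ supported in $\mathcal K$. The equation is
$$z=z^0+\int_5^t\mathcal C(t-t')[F(\bar w+z)-F(\bar w)]\,dt', \tag{12}$$
where
$$z^0=\int_1^5\mathcal C(t-t')[F(u_t)-F(w^b)]\,dt'+\int_5^t\mathcal C(t-t')[F(\bar w)-F(w^b)]\,dt'.$$

**Step 1: the emitted wave.** We claim that
$$\|z^0\|_t\lesssim\epsilon^p,\qquad z^0=(c_0+o(1))\,\epsilon^pW[M']\quad\text{as }\epsilon,\zeta\to0,\ \ s\ge\sqrt{s_\epsilon}, \tag{13}$$
with $c_0>0$.

In the second integral, $\partial_s^2$ of the source has box norm
$$O(\epsilon^pt^{-mp})=O(\epsilon^pt^{-m\alpha}s^{1/10}\Phi^+).$$
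By Lemma 3 and $m\alpha>1$, this integral has norm $O(\epsilon^p)$ and pointwise size $O(\epsilon^p\zeta^{1/10}W^+)$.

The first integral has norm $O(\epsilon^p)$ by Proposition 6(b) and Lemma 3. For its asymptotics, take a sequence of points with $\epsilon,\zeta\to0$. Rescale in units $(t,\zeta,\sqrt{t\zeta})$, and note that $t\zeta\ge1$ and $t\to\infty$.

After normalization, $g$ differs from $s^{p-2}$ times a mass-preserving contraction of $\Gamma$ by $o(1)$ in $L^1$, on each slab $c\le s\le C$. By (6), the normalized difference between $\partial_s^2$ of the first integral and $c_0\epsilon^p\partial_s^2W[M']$ tends to zero in distributions. By Lemma 3 and (N1), it tends to zero locally uniformly.

On the line along which we integrate in $s$, this difference is dominated by $Cs^{p-2}\max(1,s)^{-m}$. Integrating twice from infinity proves (13).

Where $\zeta$ is bounded below, $|z^0|\lesssim\epsilon^pt^{-m}\ll\bar w$. Where $\zeta$ is small, $z^0$ is positive by (13). So on all boxes meeting $\mathcal K$,
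$$\bar w+z^0\approx\varpi:=\epsilon t^{-m}+\epsilon^pW^+ .$$
On these boxes $W^+\lesssim\Phi^+$, and hence $[\bar w]_Q\lesssim\varpi$.

**Step 2: following the paraxial solution.** Define $T$ by $c_0\epsilon^pT^{\nu/\alpha}=1$. Then $T\to\infty$ and $T\sqrt{s_\epsilon}\to0$. Rescale in units $(T,1/T,1)$, multiply all amplitudes by $T^{1/\alpha}$, and work on $\Omega_\lambda$.

Now $\|z^0\|_t\lesssim1$ and $\int\sup\varpi^\alpha\,dt\lesssim1$. On bounded sets with $t$ bounded below, $\bar w\to0$ and $z^0\to W[M']$.

Let $\chi_D=1_{\{t\ge1/D\}}\,\chi((s+|x|^2)/D)$, with $\chi$ as in Section 5. Define $f_D$ by $\partial_s^2f_D=\chi_D\,\partial_s^2F(w_*)$, and put
$$z_a=z^0+\int^t\mathcal C(t-t')f_D\,dt'.$$

Consider the boxes on which $\chi_D\not\equiv1$. The time integral of the supremum of $\varpi^\alpha$ over these boxes is at most a constant times
$$\epsilon^\alpha+D^{-\nu}+\int_0^1t^{-p\alpha}(1+tD)^{(p-m)\alpha}\,dt. \tag{14}$$
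This tends to $0$ as $\epsilon\to0$ and $D\to\infty$.

By (5), $z_a-z^0$ vanishes unless $t\ge1/D$ and $s+|x|^2\lesssim D$. On that set, (6), Lemma 3 and (N1) show that, as $\epsilon\to0$,
$$z_a\to W[M']+\tfrac12\int_0^tS(t-t')f_D\,dt'$$
in the box norms. By (14), this limit differs from $w_*$ by $o(1)$ in norm as $D\to\infty$.

Thus, for large $D$ and then small $\epsilon$, we have $\bar w+z_a\approx\varpi$ with constants independent of $D$. So (Lip) applies. The defect of $z_a$ in (12) is bounded by
$$C\int\|F(\bar w+z_a)-F(\bar w)-f_D\|_t\,dt.$$
It is small on the boxes where $\chi_D\equiv1$ by the convergence just proved, and on the others by (14).

Lemma 4 now solves (12) on the part of $\Omega_\lambda$ after time $5/T$, with $z-z_a$ arbitrarily small. Undoing the scaling and writing $w$ for the time derivative so constructed, we obtain a $C^1$ solution
$$u=u^b+v+\Box^{-1}[F(w)-F(w^b)].$$
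Its domain is the past set
$$\Omega=\{\lambda^2Ts>1,\ \ 1\le t<T(1-\eta(\omega(\lambda^2Ts)+\delta))\}.$$
The rescaled $u_t$ satisfies (9) with $\frac13$ and $3$ in place of $\frac12$ and $2$.

**Step 3: there is no weak extension.** Suppose that $u$ extends to a global weak solution. Then $w=u_t\in L^p_{\rm loc}$ satisfies $\Box w=\partial_tF(w)$.

Move the time origin to $T$. Use units $(\ell,h,\sqrt{\ell h})$ with $\ell=\eta T$ and $h=(\lambda^2T)^{-1}$, and multiply $w$ by $\ell^{1/\alpha}$. With $\kappa_0=h/\ell\ll1$, the equation becomes
$$(\kappa_0L^2-2L\partial_s-\Delta_x)w=(\kappa_0L-\partial_s)F(w).$$
By Step 2,
$$w\approx(-t-\omega(s))^{-1/\alpha}\qquad\text{for }1<s<5,\ |x|<1,\ \omega(s)+\delta<-t<1, \tag{15}$$
with constants depending only on $p$.

Fix a smooth $\chi_0\ge0$, compactly supported in $\{\omega(3)<-t<\omega(1),\ |x|<1\}$ and equal to $1$ near $(-\omega(2),0)$. Fix a large integer $N_0$. Let $\beta(s)=(s-1)_+^{N_0}$ for $s\le4$, continued smoothly so that it vanishes for $s\ge5$. Test the equation with
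$$\Psi=\chi_0(t+\kappa_0s,x)^{N_0}\beta(s).$$
This gives
$$\int F(w)\,\chi_0^{N_0}\beta'=\int w\,(\kappa_0L^2-2L\partial_s-\Delta_x)\Psi .$$

Assume $\delta<\frac12(\omega(3)-\omega(4))$. Then on the part of $\operatorname{supp}\Psi$ with $s\ge4$, (15) bounds $w$ independently of $\delta$. For $s\le4$, the second derivatives of $\Psi$ are $O((\chi_0^{N_0}\beta')^{1/p})$. Young's inequality yields
$$\int_{s<4}F(w)\,\chi_0^{N_0}\beta'\le C(n,p).$$

On the other hand, by (15), a neighbourhood of $(t,s,x)=(-\omega(2),2,0)$ contributes at least
$$c\int_\delta^{c}y^{-p/\alpha}\,dy\gtrsim\delta^{-1/\alpha}$$
to this integral. This is a contradiction if $\delta=\delta(n,p)$ was chosen small enough in Proposition 5.

The data have support in a fixed ball and are $O(\epsilon)$ in every $C^j$. A translation and the fixed scaling $u\mapsto R_1^{1/\alpha-1}u(R_1t,R_1X)$ place them in the unit ball at time $0$. ∎

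## References

[CK] M. Christ, A. Kiselev, Maximal functions associated to filtrations, *J. Funct. Anal.* 179 (2001).

[DLW] W. Dai, M. Liu, C. Wang, Long-time existence for wave systems with derivative nonlinearities, arXiv:2611.27078.

[DW] W. Dai, C. Wang, Strichartz estimates for Klein–Gordon equations on asymptotically hyperbolic manifolds with applications, arXiv:2610.11827.

[HT] K. Hidano, K. Tsutaya, Global existence and asymptotic behavior of solutions for nonlinear wave equations, *Indiana Univ. Math. J.* 44 (1995).

[HWY] K. Hidano, C. Wang, K. Yokoyama, The Glassey conjecture with radially symmetric data, *J. Math. Pures Appl.* 98 (2012).

[J] F. John, Blow-up for quasilinear wave equations in three space dimensions, *Comm. Pure Appl. Math.* 34 (1981).

[Ka] D. Kateb, On the boundedness of the mapping $f\mapsto|f|^\mu$, $\mu>1$, on Besov spaces, *Math. Nachr.* 248/249 (2003).

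[KK] H. Kubo, K. Kubota, Generalized wave operators for a system of nonlinear wave equations in three space dimensions, arXiv preprint, September 2009.

[KKS] H. Kubo, K. Kubota, H. Sunagawa, Large time behavior of solutions to semilinear systems of wave equations, *Math. Ann.* 335 (2006).

[Kl] S. Klainerman, Uniform decay estimates and the Lorentz invariance of the classical wave equation, *Comm. Pure Appl. Math.* 38 (1985).

[KSS] M. Keel, H. Smith, C. Sogge, Almost global existence for some semilinear wave equations, *J. Anal. Math.* 87 (2002).

[L] H. Lindblad, Counterexamples to local existence for semi-linear wave equations, *Amer. J. Math.* 118 (1996).

[PT] B. Pineau, M. Taylor, On the optimal Sobolev threshold for evolution equations with rough nonlinearities, arXiv:2505.14966.

[S] T. Sideris, Global behavior of solutions to nonlinear wave equations in three dimensions, *Comm. Partial Differential Equations* 8 (1983).

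[T] N. Tzvetkov, Existence of global solutions to nonlinear massless Dirac system and wave equation with small data, *Tsukuba J. Math.* 22 (1998).

[W] T. T. Wu, Electromagnetic missiles, *J. Appl. Phys.* 57 (1985).

[Z] Y. Zhou, Blow up of solutions to the Cauchy problem for nonlinear wave equations, *Chinese Ann. Math. Ser. B* 22 (2001).
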